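\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mypara}[1]{\smallskip\noindent{\bf #1}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\Best}{\textsc{Best}}
\newcommand{\Assign}{\textsc{Assign}}
\newcommand{\Localize}{\textsc{Localize}}

\title{Lexicographically Optimal Base of a Graphic Matroid in Almost-Linear Time\\ and Applications to Tree Packing and Strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Harb, Quanrud and Chekuri \cite{HQC} identified Thorup's ideal edge loads with the lexicographically optimal base of the graphic matroid, and bounded the rate at which greedy tree packing approaches them. We show that the loads can be computed \emph{exactly} in $m^{1+o(1)}$ randomized time, for a graph with $n$ vertices, $m$ edges and polynomially bounded integer capacities. The best previous bound known to us is $mn^{1+o(1)}$ \cite{CFLLP}. The same running time follows for the strength of a graph, an optimal Tutte--Nash-Williams partition, and the entire principal sequence of partitions. The algorithm is a reduction to maximum flow. Its main tool encloses the near-minimum cuts of a directed graph in a small number of families of disjoint regions.
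\end{abstract}

\section{Introduction}
We ask how quickly one can find the lexicographically optimal base of a graphic matroid. Throughout, $G=(V,E)$ is a connected multigraph with $n$ vertices and $m$ edges. Its capacities $c$ are positive integers bounded by a polynomial in $m$. We write $E(S)$ for the edges inside a vertex set $S$, and $E(P)$ for the edges joining different classes of a partition $P$.

\mypara{Strength and ideal loads:} The \emph{strength} of $G$ is
\[
\str(G)=\min_{|P|\ge 2}\frac{c(E(P))}{|P|-1}.
\]
By the Tutte--Nash-Williams theorem, this is the value of a maximum fractional packing of spanning trees. Thorup \cite{Thorup07,Thorup08} defined the \emph{ideal loads} $\ell^*$ recursively. Take an optimal partition $P$, give each edge of $E(P)$ the load $1/\str(G)$, and recurse in each class. He used these loads in algorithms for dynamic minimum cut and for $k$-cut. Harb, Quanrud and Chekuri \cite{HQC} observed that the recursion is the dense decomposition of the graphic rank function. Hence $(c_e\ell^*(e))_{e\in E}$ is Fujishige's lexicographically optimal base \cite{Fujishige}: it minimizes $\sum_e x_e^2/c_e$ over the spanning tree polytope.

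\mypara{Iterative methods:} Greedy tree packing approximates every load within a factor $1\pm\epsilon$ after $\tilde O(m/\epsilon^3)$ spanning tree computations \cite{Thorup08}. For unit capacities, the Frank-Wolfe analysis of \cite{HQC} gives Euclidean error $\epsilon$ after $\tilde O(m/\epsilon^2)$ of them. The strength alone can be approximated in $\tilde O(m/\epsilon^2)$ time \cite{CQ}. Exact answers require an inverse polynomial $\epsilon$, and then these bounds are far from linear.

\mypara{Exact algorithms:} Cunningham \cite{Cunningham} computed the strength with $O(mn)$ maximum flows. Barahona \cite{Barahona} showed that $n$ flows suffice to minimize $c(E(P))-\tau|P|$ for one value of $\tau$. With $n$ parametric flows one obtains the strength \cite{CC,Gabow}, and even the minimizers for all $\tau$, which form the principal sequence of partitions \cite{Kolmogorov}. Maximum flow now takes almost-linear time \cite{CKLPPS,vdB}, but these methods still pay for one flow per vertex.

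Cen, Fleischmann, Li, Li and Panigrahi \cite{CFLLP} compute the ideal loads in $mn^{1+o(1)}$ time. They find the arboricity, which concerns only the smallest load, in $\sqrt n\,m^{1+o(1)}$ time. Almost-linear bounds are known for packing a fixed number of forests \cite{AK,Zhou} and for arboricity in dense graphs \cite{GHJ}.

\mypara{Densest subgraph and directed cuts:} The other problem studied in \cite{HQC}, the dense decomposition of $S\mapsto c(E(S))$, reduces to logarithmically many rounds of maximum flow. It compares $c(E(S))$ with $\tau|S|$, whereas tree packing compares it with $\tau(|S|-1)$. After a suitable orientation, the first comparison is an $s$-$t$ cut problem and the second is a \emph{global} directed cut problem \cite{Gabow,CFLLP}. Global directed cuts were solved with about $\sqrt n$ flows in \cite{CLNPQS}, and approximated in almost-linear time in \cite{Quanrud,Mosenzon}. For the ideal loads one has to find many such cuts exactly, and they may be deeply nested.

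\subsection{Contributions of the paper}
Our main result is optimal up to the $m^{o(1)}$ factor.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that runs in $m^{1+o(1)}$ time and, with high probability, outputs the exact ideal load of every edge of $G$.
\end{theorem}

\begin{corollary}\label{cor:apps}
Within the same time one can compute the strength of $G$, an optimal Tutte--Nash-Williams partition, the fractional arboricity $\max_{|S|\ge2} c(E(S))/(|S|-1)$, and a nested family of partitions containing a minimizer of $c(E(P))-\tau|P|$ for every $\tau>0$.
\end{corollary}

The main tool concerns a \emph{rooted digraph}, that is, a capacitated digraph on $V\cup\{r\}$. For $S\subseteq V$, let $d(S)$ be the capacity entering $S$. A \emph{layout} is a family of disjoint subsets of $V$, called \emph{regions}, each with a designated vertex called its \emph{center}. A layout \emph{captures} $S$ if some region $Y$ with center $t$ satisfies $t\in S\subseteq Y$.

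\begin{theorem}\label{thm:loc}
Consider a rooted digraph with at most $N$ vertices in $V$, $O(N)$ arcs, and polynomially bounded integer capacities. Let $h=\lceil\log_2N\rceil$, and suppose we are given an integer $\lambda>0$ with $d(S)\ge\lambda$ for all nonempty $S\subseteq V$. In $N^{1+o(1)}$ time one can compute $N^{o(1)}$ random layouts with the following property. Each fixed nonempty $S$ with $d(S)\le(1+\frac1{10h^2})\lambda$ is captured by one of them with high probability.
\end{theorem}

\begin{remark}
Trying geometrically spaced values of $\lambda$ and running one flow in each region also finds an exact directed minimum cut in almost-linear time. Work on that problem is moving quickly, and we claim no priority for this consequence. We do not use any directed minimum cut algorithm as a subroutine.
\end{remark}

Several ingredients come from earlier work. The orientation is classical \cite{Gabow,CFLLP}. Adding small root arcs and sampling sinks is taken from \cite{CLNPQS,Quanrud}. The merging of clusters in Lemma~\ref{lem:assign} follows the pattern of Bor\r{u}vka's algorithm. The sets in Lemma~\ref{lem:grow} are analogues of the isolating cuts of Li and Panigrahi \cite{LP}. Section~\ref{sec:general} builds on the idea of Arkhipov and Kolmogorov \cite{AK} of alternating between a pseudoforest relaxation and a directed connectivity problem.

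\mypara{Organization:} Section~\ref{sec:background} collects the tools we cite. Section~\ref{sec:strong} reduces Theorem~\ref{thm:main} to a problem with a single threshold $\tau$. Section~\ref{sec:loc} proves Theorem~\ref{thm:loc}. Section~\ref{sec:mild} solves the threshold problem when no constraint is violated by much, and Section~\ref{sec:general} removes that assumption. Routine proofs appear in the appendix.

\section{Background on flows, arborescences and orientations}\label{sec:background}
For Theorem~\ref{thm:main} we set $N=m+1$. We fix
\[
h=\lceil\log_2N\rceil,\qquad \gamma=\frac1{20h^2}.
\]
All capacities that arise are integers bounded by $N^{O(1)}$. The \emph{size} of a graph is its number of vertices plus edges. A procedure is \emph{fast} if it takes $m'N^{o(1)}$ time on inputs of size $m'$. Running a fast procedure on edge-disjoint pieces of a graph is fast, and so is repeating it $N^{o(1)}$ times.

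``With high probability'' means with failure probability $N^{-C}$, for any prescribed constant $C$. We rely on polynomially many such events, so a union bound covers them all. A run that exceeds its time bound is stopped.

We use two published theorems.

\begin{theorem}[\cite{CKLPPS,vdB}]
An integral maximum flow in a digraph with $m'$ arcs and integer capacities at most $U$ can be computed deterministically in $m'^{1+o(1)}\log (2U)$ time.
\end{theorem}

\begin{theorem}[\cite{Edmonds}]\label{thm:edmonds}
Suppose a rooted digraph with integer capacities has $d(S)\ge\lambda$ for all nonempty $S\subseteq V$, where $\lambda$ is an integer. Then there are $\lambda$ spanning arborescences rooted at $r$ that together use each arc at most as often as its capacity.
\end{theorem}

Let $c(A\to B)$ be the capacity from $A$ to $B$. Counting arcs gives
\begin{equation}\label{eq:submod}
d(S)+d(X)=d(S\cap X)+d(S\cup X)+c(S\setminus X\to X\setminus S)+c(X\setminus S\to S\setminus X).
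\end{equation}
Let $f$ be a flow that starts at $r$ and is absorbed at vertices of $V$. The cut function $d^f$ of its residual digraph satisfies
\begin{equation}\label{eq:res}
d^f(S)=d(S)-(\text{flow absorbed in }S).
\end{equation}

Now take an undirected graph, a threshold $\tau>0$ and an edge vector $x\ge0$. Define the submodular function
\[
g_x(S)=\tau|S|-x(E(S)).
\]
We write $g$ for $g_c$.

\begin{lemma}[Proof in Appendix~\ref{pf:orient}]\label{lem:orient}
Let $\tau$ be an integer, and let $x,u\ge0$ be integer edge vectors with $g_x(S)\ge0$ for all $S$. There are fast procedures that compute:
\begin{enumerate}
\item[(a)] a rooted digraph of linear size with $d(S)=g_x(S)$ for all $S\subseteq V$;
\item[(b)] an integer vector $0\le z\le u$ and a set $Y\subseteq V$, possibly empty, such that $g_{x+z}(S)\ge0$ for all $S$, $g_{x+z}(Y)=0$, and $z_e=u_e$ for every $e\notin E(Y)$.
\end{enumerate}
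\end{lemma}

\section{Strong sets and dense decompositions}\label{sec:strong}
The graphs in this section may be disconnected. Contraction keeps parallel edges and discards loops.

A nonempty set $S$ is \emph{violated} if $g(S)<\tau$, that is, if $c(E(S))>\tau(|S|-1)$. A graph is \emph{sparse} if it has no violated set. A nonempty set $A$ is \emph{strong} if every partition $P$ of $A$ is crossed by capacity at least $\tau(|P|-1)$ within $A$. Equivalently,
\begin{equation}\label{eq:strong}
g(A)-\tau\le\sum_{B\in P}\bigl(g(B)-\tau\bigr)\quad\text{for every partition $P$ of $A$.}
\end{equation}
We say $\tau$-strong and $\tau$-sparse when the threshold needs to be named. Singletons have $g=\tau$. Taking $P$ to consist of one set $B$ and singletons therefore shows that
\begin{equation}\label{eq:mono}
g(A)\le g(B)\quad\text{if $A$ is strong and $\emptyset\ne B\subseteq A$.}
\end{equation}
In particular, a strong set has $g(A)\le\tau$.

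\begin{lemma}[Proof in Appendix~\ref{pf:contract}]\label{lem:contract}
Under any contraction, the image of a strong set is strong. Under contraction of a strong set, the preimage of a strong set is strong. The union of two intersecting strong sets is strong.
\end{lemma}

For $t\in Y\subseteq V$, let $\Best(t,Y)$ be the unique maximal minimizer of $g$ over the sets $S$ with $t\in S\subseteq Y$. When $g\ge0$, Lemma~\ref{lem:orient}(a) for $G[Y]$ makes this a minimum $r$-$t$ cut computation. It is then fast in the size of $G[Y]$.

\begin{lemma}\label{lem:best}
If $G[Y-t]$ is sparse, then $\Best(t,Y)$ is strong and contains every strong subset of $Y$ that contains $t$.
\end{lemma}
\begin{proof}
Let $A=\Best(t,Y)$. In any partition of $A$, the class containing $t$ has value at least $g(A)$, and every other class has value at least $\tau$. This gives \eqref{eq:strong}. Now let $B\subseteq Y$ be strong with $t\in B$. By submodularity and \eqref{eq:mono},
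\[
g(A\cup B)\le g(A)+g(B)-g(A\cap B)\le g(A).
\]
Since $A$ is the maximal minimizer, $B\subseteq A$.
\end{proof}

The \emph{density} $\rho_G(e)$ of an edge is the largest $\tau$ for which some $\tau$-strong set contains both ends of $e$. It is the strength of an induced subgraph, so it is a fraction with denominator less than $n$. A \emph{$\tau$-decomposition} is a partition $P$ into $\tau$-strong sets such that $G/P$ is $\tau$-sparse.

\begin{lemma}[Proof in Appendix~\ref{pf:split}]\label{lem:split}
Let $P$ be a $\tau$-decomposition. If $e$ lies in a class $A$, then $\rho_G(e)=\rho_{G[A]}(e)\ge\tau$. If $e\in E(P)$, then $\rho_G(e)=\rho_{G/P}(e)\le\tau$. Moreover, in a connected graph $\ell^*(e)=1/\rho_G(e)$ for every edge $e$.
\end{lemma}

Sections~\ref{sec:loc}--\ref{sec:general} prove the following.

\begin{theorem}\label{thm:fixed}
For integer capacities and an integer $\tau>0$, a fast algorithm finds a $\tau$-decomposition with high probability.
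\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We maintain subproblems, each consisting of a graph and an interval containing all its densities. Start with $G$ and $[0,2^k]$, where $2^k$ is the least power of two that is at least $c(E)$.

In a subproblem, let $\tau$ be the midpoint of the interval. Scale to integers and find a $\tau$-decomposition $P$. Continue with $G/P$ on the lower half of the interval, and with the subgraphs induced by the classes on the upper half. Discard isolated vertices. By Lemma~\ref{lem:split}, every edge keeps its density. It also goes to exactly one subproblem, so each level has total size $O(m)$.

After $O(\log N)$ levels the intervals are shorter than $1/n^2$. Such an interval contains only one fraction with denominator less than $n$, which we recover by continued fractions. Its reciprocal is the ideal load.
\end{proof}

Corollary~\ref{cor:apps} is read off from the densities; see Appendix~\ref{pf:apps}.

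\section{Localizing near-minimum directed cuts}\label{sec:loc}

\subsection{Intuition and main technical lemmas}
Suppose $d(S)$ is close to $\lambda$, and we manage to send nearly $\lambda$ units of flow to a vertex $t\in S$. In the residual digraph, very little capacity enters $S$, while sets without sinks still have value at least $\lambda$. Our first lemma turns this gap into a region around $t$ that contains $S$.

We must serve many sampled sinks at once, and they may compete for a bottleneck. We therefore sample in small batches and make each bottleneck we meet into a source. Our second lemma shows that few sinks are ever blocked. The bottlenecks then fit inside a small set, on which we recurse.

\begin{lemma}\label{lem:assign}
Let $H$ be a rooted digraph with $|V|\le N$, and let $Q\subseteq V$. Suppose $d(A)\ge\lambda$ for all nonempty $A\subseteq V\setminus Q$. A fast procedure $\Assign(H,Q)$ returns a random map $\pi:V\to Q\cup\{r\}$ that fixes $Q$ pointwise and has the following property. For each fixed $S\subseteq V$,
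\[
\Pr[\pi(S)\not\subseteq S\cap Q]\le(h+1)\,\beta/\lambda,
\]
where $\beta$ is the capacity of the arcs with head in $S\setminus Q$ and tail outside $S$.
\end{lemma}
\begin{proof}
We maintain a partition of $V\cup\{r\}$ into clusters, each with a center, starting from singletons. Every vertex of $Q\cup\{r\}$ remains the center of its cluster. The other clusters are \emph{active}; they are subsets of $V\setminus Q$.

In a round, each active cluster $C$ computes a flow $f_C$ of value $\lambda$ from outside $C$ to its center, using only arcs with head in $C$. This flow exists because every nonempty subset of $C$ has value at least $\lambda$. The cluster picks an arc $e$ entering $C$ with probability $f_C(e)/\lambda$, and points to the cluster containing the tail of $e$.

Each weak component of the pointer graph contains either exactly one inactive cluster or a cycle of length at least two. Merge the component into one cluster. Its center is that of the inactive cluster, or that of any cluster on the cycle. The number of active clusters at least halves, so none remains after $h+1$ rounds. Let $\pi$ send each vertex to its final center. The flows of one round use disjoint arcs, so the procedure is fast.

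We track the invariant that every cluster meeting $S$ has its center in $S$. It holds initially. Suppose it holds at the start of a round, and let $C$ be an active cluster meeting $S$. A flow path of $f_C$ that starts outside $S$ ends in $S$, so it uses an arc that enters $S$ and has its head in $C$. Hence $C$ picks a tail outside $S$ with probability at most $1/\lambda$ times the capacity of these arcs. Summing over $C$ gives at most $\beta/\lambda$.

If no such tail is picked, then clusters meeting $S$ point only to clusters meeting $S$. The cluster that supplies the new center is reachable from every cluster in its component, so the invariant survives the round. A union bound over the rounds finishes the proof.
\end{proof}

\begin{lemma}\label{lem:blocked}
Let $H$ be a rooted digraph with $|V|=n$ and $d(S)\ge\lambda$ for all nonempty $S\subseteq V$. Let each of $Z_1,\dots,Z_B$ contain every vertex independently with probability $p$. Let $X_1,\dots,X_B\subseteq V$ be pairwise disjoint sets, depending arbitrarily on the samples, such that
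\[
d(X_i)\le(1-\gamma)\lambda\,|Z_i\cap X_i|\quad\text{for all }i.
\]
Then for every integer $b\ge1$,
\[
\mathbb E\sum_i|Z_i\cap X_i|\le\frac1\gamma\Bigl(\frac nb+Bnbp^2\Bigr).
\]
\end{lemma}
\begin{proof}
Fix $\lambda$ arborescences as in Theorem~\ref{thm:edmonds}. They are used only in the analysis.

We cut each arborescence $T$ into \emph{pieces}, which are arc-disjoint subtrees. A \emph{branch} at $v$ is an arc leaving $v$ together with everything below that arc. While some $v\ne r$ has at least $b$ arcs below it, take a lowest such $v$. Each branch at $v$ has at most $b$ arcs, so some of them together have at least $b$ and fewer than $2b$ arcs. Remove these branches as one piece with \emph{top} $v$. When no such $v$ remains, make each branch at $r$ a piece with top $r$.

Every piece has fewer than $2b$ arcs, and at most $n/b$ pieces have their top in $V$. A piece \emph{owns} the heads of its arcs, so each vertex of $V$ has exactly one owner. Define:
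\begin{itemize}
\item $a_T(X)$, the number of arcs of $T$ entering $X$;
\item $u_T(X)$, the number of pieces with top in $X$;
\item $q_T(Z)$, the number of pairs of vertices of $Z$ with the same owner.
\end{itemize}
A piece that owns a vertex of $X$ either has its top in $X$ or contains an arc entering $X$. Also $j\le1+\binom j2$ for all $j\ge1$. Hence for all $Z,X\subseteq V$,
\[
|Z\cap X|\le a_T(X)+u_T(X)+q_T(Z).
\]
Average over the $\lambda$ arborescences, and write $u$ and $q$ for the averages of $u_T$ and $q_T$. The average of $a_T(X)$ is at most $d(X)/\lambda$. The hypothesis on $X_i$ now gives
\[
\gamma\,|Z_i\cap X_i|\le u(X_i)+q(Z_i).
\]
The $X_i$ are disjoint, so $\sum_iu(X_i)\le n/b$. At most $nb$ pairs share an owner in each $T$, so $\mathbb E\,q(Z_i)\le nbp^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:loc}}
Set
\[
J=\lceil\sqrt h\rceil,\qquad D=2^J,\qquad\kappa=20D/\gamma^2.
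\]
Multiply all capacities and $\lambda$ by $2^h/\gamma$, so that every capacity below is an integer. For $X\subseteq V$, let $H|X$ be obtained by merging $V\setminus X$ into $r$. This does not change the value of any subset of $X$.

\begin{algorithm}[ht]
\caption{$\Localize(H)$, where $H$ has vertex set $V\cup\{r\}$ and $n=|V|$}
\begin{algorithmic}[1]
\For{$s=1,2,4,\dots,2^h$, ten independent trials each}
 \State Obtain $H_\delta$ from $H$ by adding an arc of capacity $\delta=\gamma\lambda/s$ from $r$ to every vertex
 \State $W\gets\emptyset$
 \For{$i=1$ to $\kappa^2$}
  \State Sample $Z_i\subseteq V$, taking each vertex with probability $p=1/(s\kappa^2)$
  \State In $H_\delta|(V\setminus W)$, find a maximum flow from $r$ to $Z_i\setminus W$, each sink absorbing at most $(1-\gamma)\lambda$ \label{ln:flow}
  \State Let $X_i\subseteq V\setminus W$ be the sink side of a corresponding minimum cut
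  \State $\pi\gets\Assign(\text{residual digraph},Z_i\setminus W)$
  \State Output the layout with regions $\pi^{-1}(t)$ and centers $t\in Z_i\setminus W$ \label{ln:out}
  \State $W\gets W\cup X_i$
 \EndFor
 \State In $H_\delta$, find a maximum flow from $r$ to $W$, and the sink side $X\supseteq W$ of a minimum cut \label{ln:X}
 \If{$0<|X|\le n/D$} \Comment{take $X=\emptyset$ if $W=\emptyset$}
  \State $\pi\gets\Assign(\text{residual digraph},X)$
  \State Output every layout of $\Localize(H|X)$, with each region $Y$ replaced by $\pi^{-1}(Y)$ \label{ln:lift}
 \EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

Centers are kept unchanged in line~\ref{ln:lift}. Let $d_\delta(S)=d(S)+\delta|S|$ be the cut function of $H_\delta$. Both calls to $\Assign$ are legal: sets avoiding the second argument absorb no flow, so by \eqref{eq:res} their residual value is at least $\lambda$.

In line~\ref{ln:flow}, the cut with sink side $X_i$ has capacity $d_\delta(X_i)+(1-\gamma)\lambda|(Z_i\setminus W)\setminus X_i|$. Thus every sink outside $X_i$ absorbs exactly $(1-\gamma)\lambda$. Comparing with the empty sink side gives
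\begin{equation}\label{eq:Xi}
d_\delta(X_i)\le(1-\gamma)\lambda\,|Z_i\cap X_i|.
\end{equation}

\begin{lemma}\label{lem:small}
In each trial, $|X|\le n/D$ with probability at least $9/10$.
\end{lemma}
\begin{proof}
The set $X$ minimizes $d_\delta$ over the supersets of $W=\bigcup_iX_i$. By subadditivity and \eqref{eq:Xi},
\[
\delta|X|\le d_\delta(X)\le d_\delta(W)\le\sum_id_\delta(X_i)\le\lambda\sum_i|Z_i\cap X_i|.
\]
The $X_i$ are disjoint, so Lemma~\ref{lem:blocked} applies with $B=\kappa^2$ and $b=s\kappa$. It bounds the expectation of the last sum by $2n/(\gamma s\kappa)$. Hence
\[
\mathbb E|X|\le\frac{2n}{\gamma^2\kappa}=\frac n{10D},
\]
and Markov's inequality finishes the proof.
\end{proof}

Since $D^J\ge N$, calls occur only at recursion depths $j=0,\dots,J$.

\begin{lemma}\label{lem:capture}
Consider a call at depth $j$, and a fixed nonempty $S\subseteq V$ with $d(S)\le(1+(j+2)\gamma)\lambda$. With probability at least $1/2$, some layout of this call captures $S$.
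\end{lemma}
\begin{proof}
We use downward induction on $j$. Consider a trial with $s/2<|S|\le s$. Then
\begin{equation}\label{eq:S}
d_\delta(S)\le(1+(j+3)\gamma)\lambda.
\end{equation}
Some $Z_i$ meets $S$ with probability at least $1-e^{-1/2}>0.39$. By Lemma~\ref{lem:small}, with probability at least $0.29$ this happens and also $|X|\le n/D$. Condition on such samples. They determine $X$ and the flows in lines~\ref{ln:flow} and~\ref{ln:X}.

Note that $(h+1)(J+4)\gamma\le1/2$. So the failure probability in Lemma~\ref{lem:assign} is at most $1/2$ whenever $\beta\le(J+4)\gamma\lambda$.

\emph{Case 1: $S\cap X=\emptyset$.} Then $S$ avoids every $X_i$, and hence avoids $W$ throughout the trial. Take $i$ with $Z_i\cap S\neq\emptyset$. Every vertex of $Z_i\cap S$ absorbs $(1-\gamma)\lambda$ in round $i$. By \eqref{eq:S} there is room for only one such vertex, say $t$. By \eqref{eq:res}, the residual capacity entering $S$ is at most $(j+4)\gamma\lambda$. So $\pi(S)=\{t\}$ with probability at least $1/2$, and then line~\ref{ln:out} captures $S$.

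\emph{Case 2: $S\cap X\ne\emptyset$.} A recursive call is made, so $j<J$. Minimality of $X$ gives $d_\delta(S\cup X)\ge d_\delta(X)$. By \eqref{eq:submod},
\[
d(S\cap X)\le d_\delta(S\cap X)\le d_\delta(S)\le(1+(j+3)\gamma)\lambda.
\]
By induction, the recursive call captures $S\cap X$ with probability at least $1/2$.

We next bound the residual capacity $\beta$ entering $S\setminus X$ from outside $S$, for the flow of line~\ref{ln:X}. This flow has value $d_\delta(X)$ and is absorbed in $X$. By \eqref{eq:res}, tails outside $S\cup X$ contribute at most $d_\delta(S\cup X)-d_\delta(X)$. Tails in $X\setminus S$ contribute at most the original capacity between $X\setminus S$ and $S\setminus X$, counted in both directions. Adding these and applying \eqref{eq:submod},
\[
\beta\le d_\delta(S)-d_\delta(S\cap X)\le(j+3)\gamma\lambda.
\]
So $\pi(S)\subseteq S\cap X$ with probability at least $1/2$, independently of the recursive call. If both events occur, a recursive region $Y$ with center $t\in S\cap X$ contains $S\cap X$. Then $t\in S\subseteq\pi^{-1}(Y)$, and line~\ref{ln:lift} captures $S$.

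The trial therefore succeeds with probability at least $0.29/4>1/14$. There are ten trials with this $s$, and $(13/14)^{10}<1/2$.
\end{proof}

At depth $0$ the lemma covers all $S$ with $d(S)\le(1+2\gamma)\lambda$, which is the range in Theorem~\ref{thm:loc}. We run $\Localize$ independently $O(\log N)$ times to obtain high probability.

One run contains $(10(h+1))^{O(J)}$ trials. Each trial makes $O(\kappa^2)$ flow computations and calls to $\Assign$, on digraphs at most a constant factor larger than the input. Each layout passes through line~\ref{ln:lift} at most $J$ times, in linear time each. The total number of layouts is therefore at most some
\[
L=2^{O(\sqrt h\log h)}=N^{o(1)},
\]
and the procedure is fast. This proves Theorem~\ref{thm:loc}. \qed

\section{Decomposing nearly sparse graphs}\label{sec:mild}
Assume that $\gamma\tau$ is an integer. Call a graph \emph{nearly sparse} if $g(S)\ge(1-\gamma)\tau$ for all nonempty $S$.

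Induced subgraphs inherit this property. It also survives contraction of a strong set $A$, because for $S\supseteq A$ the image of $S$ has value $g(S)+\tau-g(A)\ge g(S)$.

To \emph{localize} a nearly sparse graph, apply Theorem~\ref{thm:loc} to the digraph of Lemma~\ref{lem:orient}(a), with $\lambda=(1-\gamma)\tau$. Since $\tau\le(1+2\gamma)\lambda$, each fixed violated set and each fixed strong set is captured with high probability.

In particular, there is a fast test for sparsity. Localize, and compute $\Best(t,Y)$ for each region $Y$ with center $t$. If a violated set is captured, then the corresponding $\Best(t,Y)$ is violated.

Let $\nu(G)$ be the largest number of pairwise disjoint violated sets. We contract strong sets in two steps that together reduce $\nu$ by a constant factor.

\subsection{Finding terminals}
\begin{lemma}\label{lem:pack}
Given a nearly sparse graph $G$, a fast algorithm does the following with high probability. It contracts at most $\nu(G)$ disjoint strong sets, and the set $R$ of resulting vertices meets every violated set of the contracted graph.
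\end{lemma}
\begin{proof}
Start with $R=\emptyset$. Localize $G-R$ and compute $\Best(t,Y)$ for all regions. Choose the layout in which the most regions give a violated set. Stop if there is none.

Let $\nu=\nu(G-R)$, and fix $\nu$ disjoint violated sets of $G-R$ before localizing. All are captured, so one layout captures at least $\nu/L$ of them. They use distinct regions, because each contains the center of its region. We therefore find at least $\nu/L$ disjoint violated sets. In particular, we stop only when $G-R$ is sparse.

Order the vertices of each set found. Use binary search and the sparsity test to find the shortest prefix $Y'$ that contains a violated set. Let $t'$ be its last vertex. Then $G[Y'-t']$ is sparse, so $\Best(t',Y')$ is violated, and it is strong by Lemma~\ref{lem:best}. Contract it and add the new vertex to $R$. These searches run on disjoint subgraphs, so an iteration is fast.

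The contracted sets are violated and disjoint from the new $G-R$. Hence $\nu(G-R)$ falls by at least their number, and there are $O(L\log N)$ iterations. All contracted sets are disjoint violated sets of the original graph, so $|R|\le\nu(G)$.
\end{proof}

\subsection{Growing terminals}
Call the vertices of $R$ \emph{terminals}. We would like to contract, for each terminal, the largest strong set that contains it and no other terminal. These sets can overlap heavily, so we cannot afford to list them. Instead, random samples absorb the most widely shared vertices first.

\begin{lemma}\label{lem:grow}
Let $G$ be nearly sparse and let $G-R$ be sparse. With high probability, a fast algorithm contracts strong sets to obtain a graph $G'$ with $\nu(G')\le\frac58|R|$.
\end{lemma}
\begin{proof}
Let $k=|R|$ and $K=4L(h+1)$. Every set we contract contains a terminal, and the new vertex is again a terminal. We keep writing $G$ and $R$ for the current graph and terminals. Thus $G-R$ stays sparse.

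The algorithm has one stage for each $\mu=2^h,2^{h-1},\dots,1$.
\begin{enumerate}
\item Localize $G$. A region is \emph{heavy} if it contains more than $K\mu$ terminals, and \emph{light} otherwise.
\item Sample each terminal with probability $\min\{1,C'\ln N/\mu\}$, for a large constant $C'$.
\item For each light region $Y$ and each sampled terminal $t\in Y$, compute $\Best(t,(Y\setminus R)\cup\{t\})$.
\item Contract all these sets, merging those that intersect.
\end{enumerate}
The contracted sets are strong by Lemmas~\ref{lem:best} and~\ref{lem:contract}. With high probability each light region has $O(K\log N)$ sampled terminals, so the algorithm is fast.

For the analysis, let $S_t=\Best(t,(V\setminus R)\cup\{t\})$ in the current graph. By Lemma~\ref{lem:best}, this is the largest strong set containing $t$ and no other terminal. An original terminal is \emph{live} until it is merged with another original terminal or is declared \emph{lost}. In step~1, we declare a live $t$ lost if $S_t$ contains the center of a heavy region. The algorithm does not need to know which terminals are lost.

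The set $S_t$ of a live terminal can only shrink from stage to stage. Indeed, the preimage of the new set is strong and contains no other terminal, so it lies in the old set.

We claim that at the start of stage $\mu$, each nonterminal lies in $S_t$ for at most $\mu$ live terminals $t$. This holds initially because $k\le2^h$. Suppose it holds at stage $\mu$. With high probability every $S_t$ is captured in step~1. If $t$ is still live after step~1, then the capturing region is light, since its center lies in $S_t$. If $t$ is also sampled, then step~3 finds exactly $S_t$.

Now consider a nonterminal that lies in $S_t$ for more than $\mu/2$ terminals that are live after step~1. With high probability one of them is sampled, and the nonterminal is absorbed into a terminal. Each surviving nonterminal therefore lies in at most $\mu/2$ live sets. This proves the claim. After the last stage it shows that $S_t=\{t\}$ for all live $t$.

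A stage has at most $Lk/(K\mu)$ heavy regions. The center of each lies in at most $\mu$ live sets: for a nonterminal this is the claim, and a terminal lies only in its own set. So at most $Lk/K$ terminals are lost per stage, and at most $k/4$ in total.

Every violated set of the final graph contains a terminal. Its only terminal cannot be a live $t$, because then $g(S_t)<\tau$, whereas $S_t=\{t\}$. So it contains a lost terminal or at least two original terminals. If $k'\le k/4$ terminals were lost, then
\[
\nu(G')\le k'+\frac{k-k'}2\le\frac58k.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:mild}
A fast algorithm finds a $\tau$-decomposition of a nearly sparse graph with high probability.
\end{theorem}
\begin{proof}
Alternate Lemmas~\ref{lem:pack} and~\ref{lem:grow}. Each alternation multiplies $\nu$ by at most $5/8$, so the graph is sparse after $O(\log N)$ of them. By Lemma~\ref{lem:contract}, the preimage of each remaining vertex is strong.
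\end{proof}

\section{Decomposing general graphs}\label{sec:general}
We now prove Theorem~\ref{thm:fixed}. The plan is to introduce the capacities gradually, in increments that leave the graph nearly sparse.

Let $M=1/\gamma$, and multiply $c$ and $\tau$ by $8NM$. Then $\tau\ge8NM$, and $M$ divides $\tau$. We maintain a graph $H$, obtained by contracting sets that are strong for $c$. We also maintain an integer vector $0\le x\le c$ on its edges such that
\begin{equation}\label{eq:inv}
g_x(S)\ge\tau\quad\text{for all nonempty }S\subseteq V(H).
\end{equation}
Initially $H=G$ and $x=0$. An edge is \emph{open} if it is still an edge of $H$ and $x_e<c_e$. Otherwise it is \emph{closed}. Once all edges are closed, $H$ is sparse for $c$ and we have a $\tau$-decomposition.

\subsection{One step}
A step takes a set $I$ of open edges and an integer $\Delta\ge1$.
\begin{enumerate}
\item Set $u_e=\min\{\Delta,M(c_e-x_e)\}$ for $e\in I$, and $u_e=0$ otherwise. Obtain $z$ and $Y$ from Lemma~\ref{lem:orient}(b).
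\item Set $a_e=\lfloor z_e/M\rfloor$. Find a $\tau$-decomposition $P$ of $H$ for the capacities $x+a$, using Theorem~\ref{thm:mild}.
\item Replace $H$ by $H/P$, and $x$ by the restriction of $x+a$ to the surviving edges.
\end{enumerate}
Theorem~\ref{thm:mild} applies because $z(E(S))\le g_x(S)$, and so for nonempty $S$,
\[
g_{x+a}(S)\ge(1-1/M)\,g_x(S)\ge(1-\gamma)\tau.
\]
Since $x+a\le c$, the classes of $P$ are also strong for $c$. The step preserves \eqref{eq:inv}.

\begin{lemma}\label{lem:step}
Let $X\subseteq V(H)$, let $X'$ be its image after a step, and let $F\subseteq E(X)$ consist of the edges that survive. The new value of $X'$ is at most $g_x(X)-a(F)$, where $x$ is the vector before the step.
\end{lemma}
\begin{proof}
By \eqref{eq:inv}, each class $A$ meeting $X$ has $x(E(A\cap X))\le\tau(|A\cap X|-1)$. Summing over these $|X'|$ classes gives
\[
x(F)\ge x(E(X))-\tau(|X|-|X'|).
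\]
The new value of $X'$ is at most $\tau|X'|-x(F)-a(F)$, and the lemma follows.
\end{proof}

\subsection{Closing a fraction of the edges}
\begin{lemma}\label{lem:epoch}
Suppose $k\ge1$ edges are open, and let $q=h+1$. Then $O(Mh)$ steps suffice to close at least $k/(16q)$ of them.
\end{lemma}
\begin{proof}
We maintain a set $X$ and a set $I\subseteq E(X)$ of open edges. Initially $X=V(H)$ and $I$ contains all open edges. Let $\Phi=g_x(X)$, so that initially $\Phi\le\tau N$. As long as $I$ is nonempty, \eqref{eq:inv} gives $\Phi\ge\tau$.

Take a step with $\Delta=\lceil q\Phi/k\rceil$. Since $\Phi\ge\tau\ge k$, we have $\Delta\le2q\Phi/k$. Stop if $k/(16q)$ edges have now been closed in total. Otherwise remove the closed edges from $I$, and update as follows.

\emph{Case 1: $z(E)\le\Phi/2$.} Drop from $I$ the edges outside $E(Y)$, and replace $X$ by the image of $Y$. We have $g_x(Y)=z(E(Y))\le\Phi/2$ for the old $x$. By Lemma~\ref{lem:step}, $\Phi$ at least halves.

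Each edge of $I$ outside $E(Y)$ has $z_e=u_e$. If $u_e=M(c_e-x_e)$, the step closed it. So every dropped edge has $z_e=\Delta$, and there are at most $\Phi/(2\Delta)\le k/(2q)$ of them.

\emph{Case 2: $z(E)>\Phi/2$.} Replace $X$ by its image. The vector $a$ is supported on $E(X)$. Rounding down loses at most $k\le\Phi/(8M)$ in total. Fewer than $k/(16q)$ open edges were contracted, and together they carry at most
\[
\frac{k}{16q}\cdot\frac\Delta M\le\frac{\Phi}{8M}
\]
of $a$. The surviving edges therefore carry at least $\Phi/(2M)-\Phi/(4M)=\Phi/(4M)$. By Lemma~\ref{lem:step}, $\Phi$ is multiplied by at most $1-1/(4M)$.

The first $q$ occurrences of Case~1 drop at most $k/2$ edges. Fewer than $k/(16q)$ edges are closed before we stop, so $I$ stays nonempty through these occurrences, and $\Phi\ge\tau$. But $q$ halvings would give $\Phi\le\tau N/2^q<\tau$. Hence Case~1 occurs fewer than $q$ times, and $\Phi\ge\tau$ throughout. It follows that Case~2 occurs $O(Mh)$ times.
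\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
After $O(h^2)$ applications of Lemma~\ref{lem:epoch}, no edge is open. This takes $O(Mh^3)$ steps, each of which is fast.
\end{proof}

\mypara{Comparison to greedy tree packing:} Theorem~\ref{thm:main} removes both the error and the dependence on $\epsilon$ from the bounds of \cite{Thorup08,HQC}. On the other hand, greedy tree packing is deterministic, needs only minimum spanning trees, and produces the trees themselves. Our algorithm is Monte Carlo and returns the loads without an explicit packing. It solves flow problems of total size $m\cdot2^{O(\sqrt{\log m}\log\log m)}$. We leave open whether this overhead can be made polylogarithmic, and whether the randomness can be removed.

\appendix
\section{Proofs}

\subsection{Proof of Lemma~\ref{lem:orient}}\label{pf:orient}
For an edge vector $w$, form the following network. The source has an arc of capacity $w_e$ to a node for each edge $e$. This node has uncapacitated arcs to both ends of $e$. Each vertex has an arc of capacity $\tau$ to the sink.

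Take a maximum flow, and let $y_e$ be the flow through node $e$. Then $y(E(S))\le\tau|S|$ for all $S$. Let $Y$ be the set of vertices reachable from the source in the residual network. Their sink arcs are saturated. Any edge node that sends flow into $Y$ is reachable, so both its ends are in $Y$. Hence $y(E(Y))=\tau|Y|$. Also, every edge with $y_e<w_e$ lies in $E(Y)$.

Take $w=x$. If some $y_e<x_e$, then $g_x(Y)<0$, which is excluded. So $y=x$.

For (a), replace each edge $e=vv'$ by two arcs. The arc into $v$ has capacity equal to the flow from node $e$ to $v$, and likewise for $v'$. Give $v$ a root arc whose capacity is the unused capacity of its sink arc. Every vertex now has total incoming capacity $\tau$, and the arcs inside $S$ have capacity $x(E(S))$. Thus $d(S)=g_x(S)$.

For (b), raise $w$ to $x+u$. Augment the existing flow to a maximum flow, without using residual arcs into the source. No $y_e$ decreases, so $z=y-x$ and the new set $Y$ have the stated properties. \qed

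\subsection{Proof of Lemma~\ref{lem:contract}}\label{pf:contract}
A partition of the image of $B$ pulls back to a partition of $B$ with the same number of classes. Every edge crossing the latter also crosses the former. This proves the first claim.

For the second claim, let $A$ be strong. A set of $G/A$ that avoids the contracted vertex is unaffected, so assume $B\supseteq A$ and $B/A$ is strong. Take a partition $P$ of $B$, and suppose $j$ of its classes meet $A$. The edges inside $A$ that cross $P$ have capacity at least $\tau(j-1)$. Merging these $j$ classes gives a partition of $B/A$, which is crossed by a further capacity of at least $\tau(|P|-j)$. The total is at least $\tau(|P|-1)$.

Finally, let $A$ and $B$ be intersecting strong sets. The image of $B$ in $G/A$ is strong, and its preimage is $A\cup B$. \qed

\subsection{Proof of Lemma~\ref{lem:split}}\label{pf:split}
If $\tau'>\tau$, a $\tau'$-strong set with at least two vertices is violated at threshold $\tau$. So $G/P$ has no such set. By Lemma~\ref{lem:contract}, every $\tau'$-strong set of $G$ therefore lies in one class. This proves the statement for edges inside classes. It also shows that both densities of an edge of $E(P)$ are at most $\tau$. For $\tau'\le\tau$ the classes are $\tau'$-strong, so Lemma~\ref{lem:contract} shows that these two densities are equal.

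Now let $G$ be connected, let $\tau=\str(G)$, and let $P$ be an optimal partition. Every class is $\tau$-strong, since otherwise refining it would lower the ratio. The graph $G/P$ is $\tau$-sparse. Indeed, its full vertex set has $g=\tau$, and merging a violated proper subset would lower the ratio. So $P$ is a $\tau$-decomposition.

The set $V$ is $\tau$-strong, so the edges of $E(P)$ have density exactly $\tau$. Every other edge keeps its density within its class. This is the recursion that defines $1/\ell^*$, and induction completes the proof. \qed

\subsection{Proof of Corollary~\ref{cor:apps}}\label{pf:apps}
Let $\Pi_\tau$ be the partition into the components of $\{e:\rho_G(e)\ge\tau\}$. By Lemma~\ref{lem:contract}, its classes are the maximal $\tau$-strong sets. Sorting the densities and applying union-find represents all the partitions $\Pi_\tau$ by one tree.

Take a minimizer of $c(E(P))-\tau|P|$ with the fewest classes. Its classes are strong, since otherwise a refinement would be better. No strong set meets two classes, since merging the classes it meets would not increase the objective. So this minimizer is $\Pi_\tau$.

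By Lemma~\ref{lem:split}, the strength is the smallest density. For $\tau$ slightly above $\str(G)$, the partition $\Pi_\tau$ is nontrivial and does not depend on $\tau$. Letting $\tau$ decrease to $\str(G)$ shows that it attains the strength.

Finally, let $\tau$ be the fractional arboricity, attained by a set $S$. The graph is $\tau$-sparse, so no density exceeds $\tau$. Also $g(S)=\tau$, so $S$ is strong by \eqref{eq:strong}. Hence $\tau$ is the largest density. \qed

\end{document}
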